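\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{MainThm}{Theorem}

\theoremstyle{definition}
\newtheorem{Eg}[Thm]{Example}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Hyp}[Thm]{Hypothesis}
\newtheorem{Rmk}[Thm]{Remark}

\numberwithin{equation}{Thm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ddag}{\mathbf{D}^{\dagger}}
\newcommand{\Wach}{\mathcal{N}}
\newcommand{\Sys}{\mathcal{S}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}

\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
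\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}


\begin{document}
\title{Global $(\varphi,\Gamma)$-modules and the overconvergent Habiro ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a theory of $(\varphi,\Gamma)$-modules over $\QQ$ which treats all primes at once and applies to all smooth proper varieties, as sought by Davis and Kedlaya. The base ring is an overconvergent version of the Habiro ring, and the operators $q \mapsto q^n$ play the roles of both $\varphi$ and $\Gamma$. We classify the resulting modules. They are equivalent to filtered $\QQ$-vector spaces equipped, for every prime $p$, with a lattice in a de Rham representation of $G_{\QQ_p}$ having the given de Rham realization, subject to an integrality condition at almost all $p$. In particular, a global $(\varphi,\Gamma)$-module is automatically de Rham at every prime. Every cohomology group of a smooth proper variety over a number field gives such a module, with no prime excluded, and the construction is fully faithful on Artin motives and on abelian varieties.
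\end{abstract}

\maketitle

\section*{Introduction}

This paper gives a global counterpart of the equivalence between $p$-adic Galois representations and $(\varphi,\Gamma)$-modules. We begin by recalling the local statement. For a prime $p$, let $A_p^\dagger$ be the ring of Laurent series in $q-1$, with coefficients in $\ZZ_p$, which converge on some open annulus of outer radius $1$. It carries the operator $\varphi: q \mapsto q^p$ and an action of $\Gamma = \ZZ_p^\times$ by $q \mapsto q^a$. By theorems of Fontaine \cite{Fon90} and Cherbonnier--Colmez \cite{CC98}, a representation of $G_{\QQ_p}$ on a finite free $\ZZ_p$-module is the same thing as an \'etale $(\varphi,\Gamma)$-module over $A_p^\dagger$. A variety over $\QQ$ therefore has a $(\varphi,\Gamma)$-module at every prime, but these modules live over unrelated rings.

Davis and Kedlaya \cite{DK15} set out the goal of attaching to a smooth proper variety over $\QQ$ a single module of this kind, in which no prime is preferred. They proved an almost purity theorem for overconvergent Witt vectors, and used it to treat Artin motives at one prime. Their functor is faithful but not full. A construction of Kedlaya \cite{Ked13} covers other motives and remembers the rational structure on de Rham cohomology, but it too is tied to one prime. The problem of combining the advantages of the two constructions is posed in \cite{DK15}.

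We solve this problem using a ring $\HH^\dagger$ which we call the \emph{overconvergent Habiro ring}. An element of $\HH^\dagger$ is a Galois-invariant family of power series, one at each root of unity $\zeta$, with coefficients in $\QQ(\zeta)$. For every $p$, the series at roots of unity of order divisible by a high power of $p$ must come from overconvergent $p$-adic functions. For almost all $p$, all of the series must come from integral functions on $p$-adic discs. Imposing the last condition at every prime gives Habiro's ring \cite{Hab04}.

The ring $\HH^\dagger$ has endomorphisms $\psi^n: q \mapsto q^n$ for all $n \geq 1$. Seen from a prime $p$, the operator $\psi^p$ is $\varphi$, and the $\psi^a$ with $a$ prime to $p$ are dense in $\Gamma$. A \emph{global $(\varphi,\Gamma)$-module} is a finite projective $\HH^\dagger$-module with semilinear operators $\psi^n$, which descends to a finite level in the sense of Definition~\ref{psi-module} and is continuous at every prime. On the Galois side, an \emph{adelic system} consists of
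\begin{itemize}
\item a finite-dimensional filtered $\QQ$-vector space $D$, and
\item for every prime $p$, a Galois-stable lattice $T_p$ in a de Rham representation $V_p$ of $G_{\QQ_p}$, with a filtered isomorphism $D \otimes \QQ_p \cong D_{\dR}(V_p)$.
\end{itemize}
For almost all $p$, we require that $V_p$ be crystalline and that the lattice in $D_{\dR}(V_p)$ determined by $T_p$ come from one fixed lattice in $D$. This is an integral variant, with all primes present, of the structures introduced by Ogus \cite{Ogu82}; compare \cite{ABB17, CLM19}. Our principal result is the following; see Theorems~\ref{classification}, \ref{varieties} and~\ref{full faithfulness}.

\begin{MainThm}
\begin{enumerate}
\item[(a)] The tensor category of global $(\varphi,\Gamma)$-modules is equivalent to the tensor category of adelic systems.
\item[(b)] Every smooth proper variety $X$ over $\QQ$ has functorial global $(\varphi,\Gamma)$-modules $M^i(X)$. From $M^i(X)$ one recovers the filtered $\QQ$-vector space $H^i_{\dR}(X)$ and, for every prime $p$, the $(\varphi,\Gamma)$-module of the $p$-adic \'etale cohomology modulo torsion.
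\item[(c)] The construction is fully faithful, with integral coefficients, on Artin motives and on abelian varieties.
\end{enumerate}
\end{MainThm}

The definition of a global $(\varphi,\Gamma)$-module makes no mention of filtrations or of Hodge--Tate weights. Part (a) says that they are forced: such a module is de Rham at every prime, with weights independent of the prime. The reason is that one rational operator $\psi^n$ has to vary continuously in several $p$-adic topologies, which the six exponentials theorem allows only for algebraic actions (Theorem~\ref{continuity}). The other global ingredient is a patching theorem for projective modules (Theorem~\ref{patching}), which takes over the role played by almost purity in \cite{DK15}. Part (c) follows from (a) together with Chebotarev's theorem and Bost's algebraicity theorem \cite{Bos01}.

Several global constructions have appeared since \cite{DK15}. The $q$-de Rham cohomology of Scholze and Bhatt--Scholze \cite{Sch17, BS22} is defined over $\ZZ[[q-1]]$ for smooth schemes over $\ZZ$, and acquires its Frobenius after $p$-adic completion. Garoufalidis, Scholze, Wheeler and Zagier \cite{GSWZ} define the Habiro ring of a number field after inverting the discriminant. Bouis and Gazda \cite{BG26} construct Frobenius maps between truncations of these rings. Wagner \cite{Wag25} constructs Habiro cohomology for smooth schemes over $\ZZ$ on which the primes up to the dimension are invertible; he also describes there an analytic theory proposed by Scholze. The algebraic theories just listed retain no $p$-adic information at a prime of bad reduction, and to our knowledge none of these theories comes with a classification of its modules. The modules $M^i(X)$ retain the full local Galois representation at every prime, including the small primes and the bad ones. On the other hand, Wagner constructs complexes of sheaves, whereas we only construct cohomology groups modulo torsion, and we do not compare the two.

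Some of the ideas used here come from elsewhere. Cutting down the base ring in order to remember a rational structure is Kedlaya's idea \cite{Ked13}. The use of all the operators $\psi^n$ as a global Frobenius follows Borger \cite{Bor09}. Gluing along roots of unity is the method of \cite{Hab04, GSWZ, Wag25}, and our modification of Wach modules at $q=1$ is the analogue of Wagner's passage from the $q$-de Rham complex to the $q$-Hodge complex. The transcendence argument is modeled on Serre's proof of local algebraicity \cite[Chapter~III]{Ser68}.

Two of the hopes expressed in \cite{DK15} or suggested by it are not realized here. We impose no condition at the archimedean place. We also do not prove full faithfulness for all pure motives, which by Remark~\ref{limits} amounts to a form of a conjecture of Ogus.

\section{Background on $(\varphi,\Gamma)$-modules}
\label{sec:local}

\begin{Hyp}
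Throughout the paper, fix embeddings $\Qbar \subset \Qbar_p$ and primitive $m$-th roots of unity $\zeta_m \in \Qbar$ with $\zeta_{mn}^n = \zeta_m$. Filtrations are decreasing, exhaustive and separated. ``Almost all'' means all but finitely many.

In \S\S\ref{sec:local}--\ref{sec:crystalline}, fix a prime $p$, and put $\Gamma = \ZZ_p^\times$ and $K_j = \QQ_p(\zeta_{p^j})$. Let $T$ be a finite free $\ZZ_p$-module of rank $d$ with a continuous action of $G_{\QQ_p}$, and put $V = T[p^{-1}]$.
\end{Hyp}

\begin{Def}
Put $\pi = q-1$. Let $U_0$ be the disc $|\pi| < 1$ and let $U_1$ be the punctured disc. For $k \geq 2$, let $U_k$ be the annulus
\[
|p|^{1/r_k} < |\pi| < 1, \qquad r_k = p^{k-2}(p-1).
\]
The point $q = \zeta_{p^j}$ lies in $U_k$ if and only if $j \geq k$. Let $A^{k,+}$ be the ring of analytic functions over $\QQ_p$ on $U_k$ which are bounded by $1$. Thus $A^{0,+} = A^{1,+} = \ZZ_p[[\pi]]$, while for $k \geq 2$ the ring $A^{k,+}$ consists of the series $\sum_{i \in \ZZ} a_i \pi^i$ with $v_p(a_i) \geq \max\{0, -i/r_k\}$. Put
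\[
A^0 = A^{0,+}, \qquad A^k = A^{k,+}[\pi^{-1}] \quad (k \geq 1), \qquad A^\dagger = \bigcup_k A^k.
\]
The ring $A^\dagger$ is a discrete valuation ring with uniformizer $p$. Each set $\pi^{-c} A^{k,+}$ is compact for the topology of coefficientwise convergence.
\end{Def}

\begin{Def}
Put $\varphi(q) = q^p$ and $\gamma_a(q) = q^a$ for $a \in \Gamma$. Then $\Gamma$ preserves each $\pi^{-c}A^{k,+}$, and $\varphi(A^k) \subseteq A^{k+1}$. For $k \geq 2$, the map $\varphi: U_{k+1} \to U_k$ is a Galois cover with group $\mu_p$, and $|\varphi(\pi)| = |\pi|^p$ on $U_{k+1}$.

For $j \geq k$, Taylor expansion at $\zeta_{p^j}$ gives an injective homomorphism
\[
\iota_j: A^k \to K_j[[t]], \qquad q \mapsto \zeta_{p^j} \exp(t/p^j).
\]
We have $\iota_{j+1} \circ \varphi = \iota_j$. The map $\iota_j$ is $\Gamma$-equivariant if $a \in \Gamma$ acts by $\zeta_{p^j} \mapsto \zeta_{p^j}^a$ and $t \mapsto at$. Give $K_j[[t]]$ the topology of coefficientwise $p$-adic convergence. Then $\iota_j$ is continuous on each compact set $\pi^{-c} A^{k,+} \subseteq A^k$, so it maps this set homeomorphically onto a closed subset.
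\end{Def}

\begin{Def}
An \emph{\'etale $\varphi$-module} is a finite free $A^\dagger$-module with a semilinear operator $\varphi$ whose matrix is invertible. It is an \emph{\'etale $(\varphi,\Gamma)$-module} if it also has a semilinear action of $\Gamma$ which commutes with $\varphi$ and is continuous. Here continuity means that the entries of the matrix of $\gamma_a$ are continuous functions $\Gamma \to \pi^{-c}A^{k,+}$ for some $c$ and $k$.
\end{Def}

The following bound shows that this notion of continuity agrees with the usual one.

\begin{Lem} \label{uniform bound}
Fix a basis of an \'etale $\varphi$-module. There exist $c$ and $k$ such that, for every $a \in \Gamma$, the matrix $G$ of any $\gamma_a$-semilinear endomorphism commuting with $\varphi$ has entries in $\pi^{-c} A^{k,+}$.
\end{Lem}
\begin{proof}
Let $F$ be the matrix of $\varphi$. Choose $k \geq 2$ and $b \geq 0$ such that $F$ and $F^{-1}$ have entries in $\pi^{-b} A^{k,+}$. We have $\varphi(G) = F^{-1} G \gamma_a(F)$. Suppose that $G$ has entries in $\pi^{-c} A^{l,+}$ with $l > k$. Then $\varphi(G)$ extends to $U_l$ and is bounded there by $|\pi|^{-c-2b}$. It is $\mu_p$-invariant, so $G$ extends to $U_{l-1}$ and has entries in $\pi^{-c'} A^{l-1,+}$, where $c' = \lceil (c+2b)/p \rceil$. Now $c' \leq \max\{c-1, 2b+1\}$, and we may start with $l$ as large as we like. By iterating, we find that $G$ has entries in $\pi^{-2b-1} A^{k,+}$.
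\end{proof}

\begin{Thm} \label{CC}
There is an exact tensor equivalence $T \mapsto \Ddag(T)$ from representations of $G_{\QQ_p}$ on finite free $\ZZ_p$-modules to \'etale $(\varphi,\Gamma)$-modules.
\end{Thm}
\begin{proof}
See \cite{Fon90, CC98}, or \cite{Ked15} for a treatment in this form.
\end{proof}

\begin{Def}
A \emph{model of level $k$} of $T$ is the $A^k$-span $L$ of a basis of $\Ddag(T)$, such that $L$ is $\Gamma$-stable and $\varphi(L)$ generates $A^{k+1}L$. By Lemma~\ref{uniform bound}, any basis spans a model of every sufficiently large level. For $j \geq k$, put
\[
L_j = K_j[[t]] \otimes_{\iota_j, A^k} L,
\]
and write $\iota_j: L \to L_j$ for the natural map. The rule $\iota_j(x) \mapsto \iota_{j+1}(\varphi x)$ defines a $\Gamma$-equivariant \emph{transition map} $L_j \to L_{j+1}$, which identifies $L_{j+1}$ with $K_{j+1}[[t]] \otimes_{K_j[[t]]} L_j$. We say that $L$ is \emph{split} if $L_k[t^{-1}]$ is spanned over $K_k((t))$ by $\Gamma$-invariant vectors.
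\end{Def}

\begin{Thm} \label{de Rham}
For any model $L$, there is a natural isomorphism
\[
D_{\dR}(V) \cong \varinjlim_j L_j[t^{-1}]^\Gamma,
\]
compatible with tensor products, under which $\Fil^i$ corresponds to $\varinjlim_j (t^i L_j)^\Gamma$. It is induced by the maps $\varphi^{-j}: L \to B_{\dR}^+ \otimes V$, which are defined for large $j$.
\end{Thm}
\begin{proof}
See \cite[\S 3]{Fon04} and \cite[\S 5.3]{Ber02}.
\end{proof}

\begin{Lem} \label{stable lattices}
Let $D$ be a finite-dimensional $\QQ_p$-vector space with trivial action of $\Gamma$, and let $W$ be a $\Gamma$-stable $K_j[[t]]$-lattice in $D \otimes K_j((t))$. Put $\Fil^i D = D \cap t^i W$. Then
\[
W = \Fil^0(D \otimes K_j((t))) := \sum_i \Fil^i D \otimes t^{-i} K_j[[t]].
\]
\end{Lem}
\begin{proof}
An element of $\Gamma$ of infinite order which fixes $K_j$ acts on the spaces $D \otimes t^i K_j$ by distinct scalars. Hence $W$ is graded by powers of $t$. Each graded piece is a $K_j$-subspace stable under $\Gal(K_j/\QQ_p)$, so it is defined over $\QQ_p$.
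\end{proof}

\begin{Cor} \label{split models}
The representation $V$ is de Rham if and only if $T$ has a split model. For a split model $L$ of level $k$ and all $j \geq k$, we have
\[
L_j = \Fil^0(D_{\dR}(V) \otimes K_j((t))),
\]
and the transition maps are the inclusions.
\end{Cor}
\begin{proof}
Since $K_j((t))^\Gamma = \QQ_p$, invariant vectors which are independent over $\QQ_p$ are independent over $K_j((t))$. Now apply Theorem~\ref{de Rham} and Lemma~\ref{stable lattices}.
\end{proof}

\section{Crystalline representations}
\label{sec:crystalline}

We next determine when a split model can be chosen on the whole disc. Put $\xi = \varphi(\pi)/\pi$. This is a prime element of $A^0$ which vanishes at $q = \zeta_p$.

\begin{Def}
A \emph{Wach module} for $T$ is the $A^0$-span $\Wach$ of a basis of $\Ddag(T)$, such that $\Wach$ is $\Gamma$-stable, $\Gamma$ acts trivially on $\Wach/\pi\Wach$, and the matrix of $\varphi$ lies in $\GL_d(A^0[\xi^{-1}])$. We define $\Wach_j$ for $j \geq 0$ as for models.
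\end{Def}

\begin{Thm} \label{Wach}
The representation $V$ is crystalline if and only if $T$ has a Wach module. The Wach module is then unique, and it is functorial in $T$.
\end{Thm}
\begin{proof}
This is \cite[\S III.4]{Ber04}, which builds on \cite{Wac96, Col99}.
\end{proof}

\begin{Prop} \label{level zero}
The representation $V$ is crystalline if and only if $T$ has a split model $L$ of level $0$. This model is then unique and functorial in $T$. It is related to the Wach module by
\[
\Wach[\pi^{-1}] = L[\pi^{-1}], \qquad \Wach_0 = D_{\dR}(V)[[t]] \subseteq L_0[t^{-1}].
\]
\end{Prop}
\begin{proof}
For a finite free $A^0$-module $L$ and a $\QQ_p[[t]]$-lattice $W$ in $L_0[t^{-1}]$, put $L\langle W \rangle = L[\pi^{-1}] \cap W$. For large $h$, this module lies between $\pi^h L$ and $\pi^{-h}L$, and $\pi^{-h}L/L\langle W \rangle$ has no $p$-torsion. Since $A^0$ is a regular local ring of dimension $2$, it follows that $L\langle W \rangle$ is free. We have $L\langle W \rangle_0 = W$, because $(\pi^{-h}L/\pi^h L)[p^{-1}] = t^{-h}L_0/t^h L_0$. We also have $L \langle L_0 \rangle = L$.

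Suppose that $L$ is a split model of level $0$. Put $D = L_0[t^{-1}]^\Gamma$ and $\Wach = L\langle D[[t]] \rangle$. Then $\Gamma$ acts trivially on $\Wach/\pi \Wach \subseteq D$. The matrix of $\varphi$ on $\Wach$ lies in $\GL_d(A^0[(\pi\xi)^{-1}])$. Now $\varphi$ induces a bijection of $L_0[t^{-1}] = D((t))$ which is semilinear for $t \mapsto pt$ and commutes with $\Gamma$. This bijection preserves $D$, and hence $D[[t]]$. So the matrix of $\varphi$ and its inverse have no pole along $\pi$, and $\Wach$ is a Wach module.

Conversely, let $\Wach$ be a Wach module. The group $\Gamma$ acts on $t^i\Wach_0/t^{i+1}\Wach_0$ by $a \mapsto a^i$, so $\Wach_0 = D[[t]]$ with $D = \Wach_0^\Gamma$. The operator $\varphi$ identifies $\Wach_1[t^{-1}]$ with $D \otimes K_1((t))$. By Lemma~\ref{stable lattices}, $\Wach_1 = \Fil^0(D \otimes K_1((t)))$ for a unique filtration on $D$. Put $L = \Wach\langle \Fil^0(D((t))) \rangle$. Then $L_1 = \Wach_1$, and $\varphi$ carries a basis of $L_0$ to a basis of $L_1$. The matrix of $\varphi$ on $L$ lies in $\GL_d(A^0[(\pi\xi)^{-1}])$, and we have just seen that neither it nor its inverse has a pole along $\xi$. Hence $L$ is a split model of level $0$.

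For a split model of level $0$, the lattice $L_0$ is determined by $L_1 = \Wach_1$. The two constructions are therefore mutually inverse, and the proposition follows from Theorem~\ref{Wach}.
\end{proof}

\begin{Def}
For $V$ crystalline, the \emph{de Rham lattice} of $T$ is
\[
\Delta(T) = \Wach/\pi\Wach \subseteq \Wach_0/t\Wach_0 = D_{\dR}(V).
\]
We say that a filtered vector space $D$ has \emph{width at most $h$} if $\Fil^{-h} D = D$ and $\Fil^{h+1} D = 0$.
\end{Def}

The next two lemmas are used when the width is fixed and $p$ is large.

\begin{Lem} \label{truncation}
Suppose that $V$ is crystalline and that $D = D_{\dR}(V)$ has width at most $h$. Let $L$ be the split model of level $0$. If $e \geq 1$ and $p > 2h+e$, then $L$ has the same image in $L_0/t^e L_0$ as
\[
\bigoplus_{i} t^{-i} (\Delta(T) \cap \Fil^i D).
\]
\end{Lem}
\begin{proof}
We have $t^h D[[t]] \subseteq L_0 \subseteq t^{-h}D[[t]]$. Consider the $\ZZ_p$-lattice
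\[
\pi^{-h}\Wach/\pi^{h+e}\Wach \subseteq \bigoplus_{-h \leq i < h+e} t^i D.
\]
The subgroup $\mu_{p-1}$ of $\Gamma$ acts on the summands by distinct characters, so this lattice is graded. Its piece of degree $i$ is $\pi^i\Wach/\pi^{i+1}\Wach = t^i \Delta(T)$. Since $L = \pi^{-h}\Wach \cap L_0$ and $t^{h+e}D[[t]] \subseteq t^e L_0$, the claim follows.
\end{proof}

\begin{Lem} \label{integral maps}
Let $u: V \to V'$ be a morphism of crystalline representations with stable lattices $T$ and $T'$. Suppose that $D_{\dR}(V)$ and $D_{\dR}(V')$ have width at most $h$, and that $p > 2h+1$. If $u(\Delta(T)) \subseteq \Delta(T')$, then $u(T) \subseteq T'$.
\end{Lem}
\begin{proof}
Otherwise, let $r \geq 1$ be minimal such that $p^r u(T) \subseteq T'$. Let $U$ be the reduction modulo $p$ of the matrix of $p^r u$ on Wach modules. Then $U$ is nonzero, and its $\pi$-adic valuation $s$ is positive. Comparing leading terms in the condition of $\Gamma$-equivariance shows that $p-1$ divides $s$.

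Let $F$ and $F'$ be the matrices of $\varphi$ on the two Wach modules. By the description of $\Wach_1$ in the proof of Proposition~\ref{level zero}, the matrices $\xi^h F^{-1}$ and $\xi^h F'$ have entries in $A^0$. Modulo $p$, we have $\xi = \pi^{p-1}$ and $U = F' \varphi(U) F^{-1}$. Hence $s \geq ps - 2h(p-1)$, so $s \leq 2h < p-1$. This is a contradiction.
\end{proof}

\section{Overconvergent Habiro rings}

We now let $p$ vary, and add a subscript $p$ to the rings of \S\ref{sec:local}. Let $\NN$ be the multiplicative monoid of positive integers. For $a$ prime to $m$, let $\sigma_a$ be the automorphism $\zeta_m \mapsto \zeta_m^a$ of $\QQ(\zeta_m)$.

\begin{Def}
Put $(q)_e = (1-q)(1-q^2)\cdots(1-q^e)$. Define
\begin{align*}
P &= \varprojlim_e \QQ[q]/(q)_e = \prod_{m \in \NN} P_m, & P_m &= \QQ(\zeta_m)[[t]], \\
P^{(p)} &= \varprojlim_e \QQ_p[q]/(q)_e = \prod_{m \in \NN} P^{(p)}_m, & P^{(p)}_m &= (\QQ_p \otimes \QQ(\zeta_m))[[t]],
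\end{align*}
where $q$ has $m$-th component $\zeta_m \exp(t/m)$. We regard $P$ as a subring of $P^{(p)}$. For $n \in \NN$, the substitution $q \mapsto q^n$ defines an endomorphism $\psi^n$ of both rings. Explicitly, if $g = \gcd(m,n)$, then $(\psi^n f)_m$ is obtained from $f_{m/g}$ by applying $\sigma_{n/g}$ to the coefficients and replacing $t$ by $(n/g)t$.
\end{Def}

\begin{Def}
For $m$ prime to $p$, we call $\{mp^j: j \geq 0\}$ the \emph{$m$-th branch} at $p$. Since $P^{(p)}_{mp^j} = \ZZ[\zeta_m] \otimes K_j[[t]]$, we have an embedding
\begin{equation} \label{branch embedding}
\ZZ[\zeta_m] \otimes A_p^k \to \prod_{j \geq k} P^{(p)}_{mp^j}, \qquad c \otimes f \mapsto (\sigma_p^{-j}(c) \otimes \iota_j(f))_{j \geq k}.
\end{equation}
It sends $\zeta_m \otimes (1+\pi)^{1/m}$ to $q$, so it is Taylor expansion on the residue discs of the primitive $m$-th roots of unity. Define
\[
C_p^k = \prod_{p \nmid m} \Big( (\ZZ[\zeta_m] \otimes A_p^k) \times \prod_{j<k} P^{(p)}_{mp^j} \Big) \subseteq P^{(p)},
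\]
and define $C_p^{k,+}$ in the same way using $A_p^{k,+}$. Both rings contain $\ZZ_p[q]$, and $C_p^k \subseteq C_p^{k+1}$. For $k = 0$, the $m$-th factor is the completion of $\ZZ_p[q]$ along the ideal generated by $p$ and the $m$-th cyclotomic polynomial. Thus $C_p^0 = \varprojlim_e \ZZ_p[q]/(q)_e$.
\end{Def}

\begin{Def}
For $N \in \NN$, the \emph{Habiro ring of level $N$} is
\[
\HH_N = \{ f \in P: f \in C_p^{v_p(N)} \text{ for every prime } p\}.
\]
In particular, $\HH_1 = \varprojlim_e \ZZ[q]/(q)_e$ is the Habiro ring. We have $\HH_N \subseteq \HH_{N'}$ when $N$ divides $N'$. The \emph{overconvergent Habiro ring} is $\HH^\dagger = \bigcup_N \HH_N$.
\end{Def}

\begin{Lem} \label{psi on rings}
We have $\psi^n(C_p^k) \subseteq C_p^{k+v_p(n)}$, and hence $\psi^n(\HH_N) \subseteq \HH_{Nn}$. Projection to the first branch gives homomorphisms $\HH_N \to A_p^{v_p(N)}$ and $\HH^\dagger \to A_p^\dagger$. They carry $\psi^p$ to $\varphi$, and $\psi^a$ to $\gamma_a$ for $a$ prime to $p$.
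\end{Lem}
\begin{proof}
It suffices to treat $\psi^\ell$ for $\ell$ prime. We describe its effect on the $m$-th branch in terms of \eqref{branch embedding}. If $\ell = p$, it is $\sigma_p \otimes \varphi$, because $(\psi^p f)_{mp^{j+1}} = f_{mp^j}$. If $\ell \nmid pm$, it is $\sigma_\ell \otimes \gamma_\ell$. If $\ell \mid m$, it is the inclusion $\ZZ[\zeta_{m/\ell}] \otimes A_p^k \to \ZZ[\zeta_m] \otimes A_p^k$ from the branch of index $m/\ell$.
\end{proof}

\begin{Rmk}
The rings of \cite{DK15} are inverse limits of finite Witt vectors along Frobenius. Sending $q$ to the system of Teichm\"uller lifts $[\zeta_m]$ maps $\HH_1$ to the inverse limit of this kind formed from the big Witt vectors of $\ZZ[\mu_\infty]$. The ghost components of the image of $f$ are the values $f(\zeta_m)$. We keep the entire Taylor series, because its higher terms will carry the Hodge filtration.
\end{Rmk}

\section{Patching}
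\label{sec:patching}

\begin{Hyp}
Throughout \S\ref{sec:patching}, fix $N$, and write $C_p = C_p^{v_p(N)}$ and $C_p^+ = C_p^{v_p(N),+}$.
\end{Hyp}

\begin{Def}
A \emph{patching datum} consists of a finite free $P$-module $E$ and, for every prime $p$, the $C_p$-span $E_p$ of a basis of $P^{(p)} \otimes_P E$. Fix a basis of $E$. The datum is \emph{coherent} if, for each $e$, the image of $E_p$ modulo $(q)_e$ is the $\ZZ_p[q]$-span of this basis for almost all $p$. The exceptional set of primes may depend on $e$. The condition does not depend on the basis, since two lattices in a finite-dimensional $\QQ$-vector space agree at almost all primes.
\end{Def}

\begin{Lem} \label{intersection}
Let $M$ be a finite projective $\HH_N$-module.
\begin{enumerate}
\item[(a)] An element of $P \otimes M$ belongs to $M$ if and only if it belongs to $C_p \otimes M$ for every $p$.
\item[(b)] If $P \otimes M$ and the $C_p \otimes M$ form a patching datum, then it is coherent.
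\end{enumerate}
\end{Lem}
\begin{proof}
Part (a) holds for free modules by the definition of $\HH_N$, and it passes to direct summands. For (b), the $\ZZ[q]$-span of a finite set of generators of $M$ is a lattice in $(P \otimes M)/(q)_e$. For $p \nmid N$, its $\ZZ_p$-span is the image of $C_p \otimes M$.
\end{proof}

The difficulty in the converse direction is finite generation. We obtain it from a general position argument of the kind used by Serre to split projective modules.

\begin{Lem} \label{limit of projectives}
Let $\cdots \to R_2 \to R_1 \to R_0 = 0$ be surjective ring homomorphisms. Suppose that each $R_e$ has finitely many minimal primes, and that its quotient by each of them is a Dedekind domain with infinitely many maximal ideals. Let $M_e$ be finite projective $R_e$-modules of rank $d$, with isomorphisms $R_e \otimes M_{e+1} \cong M_e$. Then $M = \varprojlim M_e$ is finite projective over $R = \varprojlim R_e$, and $R_e \otimes_R M = M_e$.
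\end{Lem}
\begin{proof}
We first construct compatible surjections $s_e: R_e^{2d} \to M_e$. Given $s_e$, lift the images of the basis vectors to $x_1,\dots,x_{2d} \in M_{e+1}$, and put $I = \ker(R_{e+1} \to R_e)$. These elements generate $M_{e+1}$ at every prime containing $I$, and this remains true if we change them by elements of $IM_{e+1}$.

For each minimal prime $\eta$ not containing $I$, choose a maximal ideal containing $\eta$ but not $I$. By the Chinese remainder theorem, we can change $x_1,\dots,x_d$ by elements of $IM_{e+1}$ so that they generate at these maximal ideals, and hence at each such $\eta$. Among the primes not containing $I$, they now fail to generate at only finitely many, all maximal. Change $x_{d+1},\dots,x_{2d}$ in the same way so that they generate at those. This defines $s_{e+1}$.

We next construct compatible sections $\tau_e$ of $s_e$. Given $\tau_e$, lift it to a map $\tau': M_{e+1} \to R_{e+1}^{2d}$, and choose any section $\tau''$ of $s_{e+1}$. Then $\tau_{e+1} = \tau' - \tau''(s_{e+1}\tau' - 1)$ is a section lifting $\tau_e$. The limit of the $\tau_e s_e$ is an idempotent matrix over $R$ with image $M$, and the lemma follows.
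\end{proof}

\begin{Thm} \label{patching}
For any coherent patching datum, the $\HH_N$-module
\[
M = \{x \in E: x \in E_p \text{ for every } p\}
\]
is finite projective, and we have $P \otimes M = E$ and $C_p \otimes M = E_p$ for every $p$.
\end{Thm}
\begin{proof}
Let $d$ be the rank of $E$. For each $p$, choose a basis of $E_p$ and let $E_p^+$ be its $C_p^+$-span; thus $E_p^+ = E_p$ for $p \nmid N$. Let $C_{p,e}$ and $E_{p,e}$ be the images of $C_p^+$ and $E_p^+$ modulo $(q)_e$. The ring $C_{p,e}$ contains $\ZZ_p[q]/(q)_e$, with equality for $p \nmid N$, and $E_{p,e}$ is free of rank $d$ over it. Since the rings $\ZZ[\zeta_m] \otimes A_p^{k,+}$ are compact and \eqref{branch embedding} is continuous on them, we have
\begin{equation} \label{closedness}
C_p^+ = \varprojlim_e C_{p,e}, \qquad E_p^+ = \varprojlim_e E_{p,e}.
\end{equation}

We use the following elementary fact. Let $W$ be a finite-dimensional $\QQ$-vector space. Let $W_p \subseteq W \otimes \QQ_p$ be open $\ZZ_p$-submodules, equal for almost all $p$ to the completions of one lattice. Then the group $W_0$ of vectors of $W$ lying in every $W_p$ satisfies $W_0 \otimes \ZZ_p = W_p$. Indeed, choose a lattice $W'$ contained in every $W_p$, and use that $W/W'$ is the direct sum of its $p$-primary parts. This fact and coherence give a subring $R_e \subseteq \QQ[q]/(q)_e$ and an $R_e$-submodule $M_e \subseteq E/(q)_e E$ such that
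\[
R_e \otimes \ZZ_p = C_{p,e}, \qquad M_e \otimes \ZZ_p = E_{p,e} \qquad \text{for every } p.
\]

We verify the hypotheses of Lemma~\ref{limit of projectives}. The map $R_{e+1} \to R_e$ is surjective and the map $R_e \otimes M_{e+1} \to M_e$ is bijective, because this is so after tensoring with each $\ZZ_p$. The quotients of $R_e$ by its minimal primes are rings between $\ZZ[\zeta_m]$ and $\ZZ[\zeta_m, N^{-1}]$ for $m \leq e$, so they have the required form. An integer multiple of the fixed basis of $E$ gives elements of $M_e$ which generate $E_{p,e}$ for almost all $p$. Adding finitely many elements for each remaining prime shows that $M_e$ is finitely generated. By faithfully flat descent along $\ZZ_{(p)} \to \ZZ_p$, all of its stalks are free of rank $d$. Hence $M_e$ is finite projective.

It follows that $M^+ = \varprojlim M_e$ is finite projective over $R = \varprojlim R_e$. By \eqref{closedness}, $R$ is a subring of $\HH_N$. Tensoring with a finite projective module commutes with inverse limits, so
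\[
P \otimes_R M^+ = \varprojlim_e (M_e \otimes \QQ) = E, \qquad C_p^+ \otimes_R M^+ = \varprojlim_e E_{p,e} = E_p^+.
\]
The finite projective module $\HH_N \otimes_R M^+$ therefore has base changes $E$ and $E_p$. It equals $M$ by Lemma~\ref{intersection}(a).
\end{proof}

\section{Global $(\varphi,\Gamma)$-modules}

\begin{Def} \label{psi-module}
Let $M$ be a finite projective $\HH^\dagger$-module with a semilinear action $n \mapsto \psi^n$ of the monoid $\NN$. A \emph{model of level $N$} of $M$ is a finite projective $\HH_N$-submodule $M_N$ with $\HH^\dagger \otimes M_N = M$, such that for every $n$ the operator $\psi^n$ induces an isomorphism
\[
\HH_{Nn} \otimes_{\psi^n, \HH_N} M_N \cong \HH_{Nn} M_N.
\]
In this case $\HH_{N'}M_N$ is a model for every multiple $N'$ of $N$. We call $M$ a \emph{$\psi$-module} if it has a model. Morphisms are $\HH^\dagger$-linear maps commuting with all $\psi^n$.
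\end{Def}

\begin{Def}
For a $\psi$-module $M$, the module $M^{(p)} = A_p^\dagger \otimes M$ is an \'etale $\varphi$-module with $\varphi = \psi^p$. We say that $M$ is \emph{continuous at $p$} if the action of the positive integers prime to $p$ on $M^{(p)}$ extends to an action of $\ZZ_p^\times$ making it an \'etale $(\varphi,\Gamma)$-module. A \emph{global $(\varphi,\Gamma)$-module} is a $\psi$-module which is continuous at every prime. These form a tensor category with duals.
\end{Def}

\begin{Eg} \label{Tate twist}
Let $\lambda_n \in P$ have $m$-th component $n/\gcd(m,n)$. On each branch at $p$, it is equal to a constant $p$-adic unit for $j \geq v_p(n)$. Hence $\lambda_n$ is a unit of $\HH_n$. The rule $\psi^n b = \lambda_n b$ makes $\HH^\dagger b$ a $\psi$-module with model $\HH_1 b$. At any prime $p$, we find $\varphi(b) = b$ and $\gamma_a(b) = ab$, which is the $(\varphi,\Gamma)$-module of $\ZZ_p(1)$. This example shows why $\psi^n$ must be allowed to raise the level.
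\end{Eg}

\begin{Def}
Let $W$ be a finite free $\QQ[[t]]$-module on which $\NN$ acts by bijections $\psi^n$, semilinear for $t \mapsto nt$. Define the free $P$-module $E(W) = \prod_m \QQ(\zeta_m) \otimes W$, with the semilinear action
\[
(\psi^n x)_m = (\sigma_{n/g} \otimes \psi^{n/g})(x_{m/g}), \qquad g = \gcd(m,n).
\]
For a $\psi$-module $M$, write $P \otimes M = \prod_m \widehat{M}_m$. The component $\widehat{M}_1$ is a module $W$ of this kind.
\end{Def}

\begin{Lem} \label{formal structure}
For a $\psi$-module $M$, there is a natural equivariant isomorphism $P \otimes M \cong E(\widehat{M}_1)$. Let $M_N$ be a model, and put $k = v_p(N)$ and $L = A_p^k \otimes M_N$. Then for $j \geq k$,
\begin{equation} \label{local fibers}
K_j[[t]] \otimes_{\iota_j} L = K_j[[t]] \otimes_{\QQ[[t]]} \widehat{M}_1.
\end{equation}
Here $\psi^a$ acts diagonally on the right for $a$ prime to $p$, and the transition maps induced by $\varphi$ are the inclusions.
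\end{Lem}
\begin{proof}
The operator $\psi^m$ induces an isomorphism $\QQ(\zeta_m) \otimes \widehat{M}_1 \cong \widehat{M}_m$. The identity $\psi^n \psi^{m/g} = \psi^m \psi^{n/g}$ shows that the product of these isomorphisms is equivariant. The remaining assertions follow by taking $m = p^j$.
\end{proof}

We now show that continuity is a purely algebraic condition. We use the $p$-adic six exponentials theorem of Lang and Serre \cite{Ser66}, in the following form. Suppose that $x_1,x_2,x_3 \in \Cp$ are linearly independent over $\QQ$, that $y_1,y_2 \in \Cp$ are linearly independent over $\QQ$, and that all six series $\exp(x_i y_j)$ converge. Then at least one of their sums is transcendental.

\begin{Thm} \label{continuity}
For a $\psi$-module $M$, the following conditions are equivalent.
\begin{enumerate}
\item[(a)] $M$ is continuous at every prime.
\item[(b)] $M$ is continuous at two distinct primes.
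\item[(c)] There are a basis $w_1,\dots,w_d$ of $\widehat{M}_1$ and integers $s_1,\dots,s_d$ such that $\psi^n w_i = n^{s_i} w_i$ for all $n$.
\end{enumerate}
\end{Thm}
\begin{proof}
Clearly (a) implies (b). Suppose that $M$ is continuous at two primes $p \neq p'$. Fix $e$, and let $\rho$ be the representation of $\NN$ on the finite-dimensional $\QQ$-vector space $W = \widehat{M}_1/t^e\widehat{M}_1$. By \eqref{local fibers} for large $j$, the restriction of $\rho$ to the integers prime to $p$ extends to a continuous representation of $\ZZ_p^\times$ on $W \otimes \QQ_p$. The same holds for $p'$.

Let $\chi$ be an eigencharacter of $\rho$, with values in a number field $K \subset \Qbar$. There exist $s \in \Qbar_p$ and $r \geq 2$ such that $\chi(a) = \exp(s \log_p a)$ whenever $a \equiv 1 \pmod{p^r}$. Choose three distinct primes $\ell_i \equiv 1 \pmod{p^r}$ which are unramified in $K$. Their $p$-adic logarithms are linearly independent over $\QQ$, and the six numbers $\ell_i$ and $\chi(\ell_i)$ are algebraic. Hence $s \in \QQ$. The valuation of $\chi(\ell_1) \in K$ at a place above $\ell_1$ is $s$, so $s \in \ZZ$. Thus $\chi(a) = a^s \epsilon(a)$ for $a$ prime to $p$, where $\epsilon$ is a Dirichlet character modulo a power of $p$. Similarly $\chi(a) = a^{s'}\epsilon'(a)$ for $a$ prime to $p'$. Comparing these formulas on integers prime to $pp'$ gives $s = s'$, and then $\epsilon = \epsilon' = 1$ by the Chinese remainder theorem. Every prime differs from $p$ or from $p'$, so $\chi(n) = n^s$ for all $n$.

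On the generalized eigenspace of $\chi$ in $W$, the operator $n^{-s}\rho(n)$ is unipotent. Its logarithm $Y(n)$ is a rational matrix, and $Y(nn') = Y(n) + Y(n')$. By continuity, there is a matrix $X$ over $\QQ_p$ with $Y(a) = X \log_p a$ for all $a$ prime to $p$. Since $\log_p \ell_1/\log_p \ell_2$ is irrational, $X = 0$. Arguing likewise at $p'$, we get $Y(n) = 0$ for all $n$. So $\widehat{M}_1/t^e\widehat{M}_1$ is a direct sum of characters $n \mapsto n^s$ for every $e$. Lifting an eigenbasis of $\widehat{M}_1/t\widehat{M}_1$ through these quotients gives (c).

Finally, assume (c) and let $p$ be any prime. Fix a basis of $M^{(p)}$, and let $G_a$ be the matrix of $\psi^a$ for $a$ prime to $p$. By Lemma~\ref{uniform bound}, all the $G_a$ have entries in one compact set $\pi^{-c}A_p^{k,+}$. By \eqref{local fibers} and (c), for large $j$ the function $a \mapsto \iota_j(G_a)$ extends continuously to $\ZZ_p^\times$. Since $\iota_j$ is a closed embedding on this compact set, $a \mapsto G_a$ also extends continuously. The cocycle identity and commutation with $\varphi$ can be checked after applying $\iota_j$, and then they follow by density. This proves (a).
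\end{proof}

\begin{Rmk}
One prime does not suffice in (b). The $\psi$-module $\HH^\dagger b$ with $\psi^n b = (-1)^{v_p(n)} b$ is continuous only at $p$.
\end{Rmk}

\section{Classification}

\begin{Def} \label{adelic system}
An \emph{adelic system} is a tuple $\Sys = (D, (T_p, \alpha_p)_p)$, in which
\begin{enumerate}
\item[(i)] $D$ is a finite-dimensional filtered $\QQ$-vector space;
\item[(ii)] for every prime $p$, $T_p$ is a Galois-stable $\ZZ_p$-lattice in a de Rham representation $V_p$ of $G_{\QQ_p}$, and $\alpha_p: D \otimes \QQ_p \cong D_{\dR}(V_p)$ is an isomorphism of filtered vector spaces;
\item[(iii)] $V_p$ is crystalline for almost all $p$;
\item[(iv)] for one, and hence any, $\ZZ$-lattice $D_\ZZ \subseteq D$, we have $\alpha_p(D_\ZZ \otimes \ZZ_p) = \Delta(T_p)$ for almost all $p$.
\end{enumerate}
A morphism is a filtered map $u: D \to D'$ together with equivariant maps $u_p: T_p \to T'_p$ which induce $u \otimes \QQ_p$. The maps $u_p$ are determined by $u$.
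\end{Def}

The rest of this section is devoted to the following theorem and a corollary.

\begin{Thm} \label{classification}
There is an equivalence of tensor categories $M \mapsto \Sys(M)$ from global $(\varphi,\Gamma)$-modules to adelic systems, characterized by
\[
D = \widehat{M}_1[t^{-1}]^{\psi = 1}, \qquad \Fil^i D = D \cap t^i \widehat{M}_1, \qquad \Ddag(T_p) = M^{(p)},
\]
with $\alpha_p$ induced by \eqref{local fibers}. The primes at which $V_p$ is not crystalline divide the level of every model of $M$, and there is a model whose level has no other prime factors.
\end{Thm}

We first pass from Galois representations to patching data.

\begin{Def} \label{associated datum}
Let $(D,(T_p,\alpha_p)_p)$ satisfy (i)--(iii) of Definition~\ref{adelic system}. Suppose given $N$ and, for every $p$, a split model $L^{(p)}$ of $T_p$ of level $k = v_p(N)$. Put
\[
W = \Fil^0(D \otimes \QQ((t))), \qquad E = E(W),
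\]
with $\NN$ acting trivially on $D$. By Corollary~\ref{split models}, $\alpha_p$ identifies $L^{(p)}_j$ with $K_j[[t]] \otimes_{\QQ[[t]]} W$ for $j \geq k$. Let $E_p$ be the set of $x \in P^{(p)} \otimes_P E$ such that, for every $m$ prime to $p$, the sequence $(x_{mp^j})_{j \geq k}$ lies in the image of $\ZZ[\zeta_m] \otimes L^{(p)}$ under
\[
c \otimes y \mapsto (\sigma_p^{-j}(c) \otimes \iota_j(y))_{j \geq k}.
\]
\end{Def}

\begin{Lem} \label{properties of datum}
Keep the notation of Definition~\ref{associated datum}.
\begin{enumerate}
\item[(a)] The modules $E$ and $E_p$ form a patching datum of level $N$.
\item[(b)] The operator $\psi^n$ carries a basis of $E_p$ to a basis of $C_p^{v_p(Nn)} E_p$.
\item[(c)] The datum is coherent if and only if condition (iv) of Definition~\ref{adelic system} holds.
\end{enumerate}
\end{Lem}
\begin{proof}
For (a), a basis of $E_p$ is obtained by taking $\iota_j$ of a basis of $L^{(p)}$ in the components $mp^j$ with $j \geq k$, and a basis of $W$ in the other components.

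For (b), note that for $k' \geq k$, the module $C_p^{k'}E_p$ is the one attached to the split model $A_p^{k'}L^{(p)}$. We may thus assume that $n = \ell$ is prime. The linearization of $\psi^\ell$ on $E$ is bijective, which takes care of the components with $j < v_p(N\ell)$. On the other components, the three formulas in the proof of Lemma~\ref{psi on rings} hold with $L^{(p)}$ in place of $A_p^k$. This is because the identifications $L^{(p)}_j = K_j[[t]] \otimes W$ respect $\Gamma$ and the transition maps. The claim now follows from the definition of a model.

For (c), suppose that $D$ has width at most $h$. Choose a basis $d_1,\dots,d_r$ of $D$ adapted to the filtration, with $d_\nu$ in degree $h_\nu$, and let $D_\ZZ$ be its span. The vectors $t^{-h_\nu}d_\nu$ form a basis of $W$, and hence of $E$. Fix $e$, and let $p > 2h+e$ be a prime not dividing $N$. Then
\[
\ZZ_p[q]/(q)_e = \prod_{m \leq e} \ZZ[\zeta_m] \otimes \ZZ_p[t]/(t^{\lfloor e/m \rfloor}),
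\]
and the indices $m \leq e$ lie on distinct branches at $p$. By Lemma~\ref{truncation}, the image of $E_p$ in the $m$-th factor is the image of
\[
\ZZ[\zeta_m] \otimes \bigoplus_i t^{-i}(\Delta(T_p) \cap \Fil^i).
\]
The $\ZZ_p[q]$-span of our basis is given by the same formula with $D_\ZZ \otimes \ZZ_p$ in place of $\Delta(T_p)$. So (iv) implies coherence. For the converse, take $e = 2h+1$ and $m = 1$. Since $t^e W \subseteq t^{h+1} D[[t]]$, we may compare the coefficients of $t^h$, and this gives $\Delta(T_p) = D_\ZZ \otimes \ZZ_p$ for almost all $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
\emph{Construction of the functor.} Let $M$ be a global $(\varphi,\Gamma)$-module with a model $M_N$. Take $w_i$ and $s_i$ as in Theorem~\ref{continuity}(c). The vectors $t^{-s_i}w_i$ form a basis of $D$, and $\widehat{M}_1 = \Fil^0(D \otimes \QQ((t)))$. Theorem~\ref{CC} defines $T_p$. Put $L^{(p)} = A_p^{v_p(N)} \otimes M_N$.

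If $p \nmid N$, then $L^{(p)}$ is free because $A_p^0$ is local. It is stable under the $\psi^a$ with $a$ prime to $p$. It is then $\Gamma$-stable by continuity, since $A_p^0$ is closed in each $\pi^{-c}A_p^{k,+}$. So $L^{(p)}$ is a model of $T_p$ of level $0$. After replacing $N$ by a power of itself, we may assume that $L^{(p)}$ is also a model of $T_p$ for each of the finitely many $p$ dividing $N$.

By density, \eqref{local fibers} is $\Gamma$-equivariant. It shows that each $L^{(p)}$ is split, with space of invariants $D \otimes \QQ_p$. By Corollary~\ref{split models}, $V_p$ is de Rham and we obtain $\alpha_p$. By Proposition~\ref{level zero}, $V_p$ is crystalline for $p \nmid N$.

We claim that the datum of Definition~\ref{associated datum} is the base change of $M_N$:
\begin{equation} \label{datum of M}
P \otimes M_N = E, \qquad C_p^{v_p(N)} \otimes M_N = E_p.
\end{equation}
The first equality is Lemma~\ref{formal structure}. The second holds on the first branch by definition. Let $m$ be prime to $p$, so that $v_p(Nm) = v_p(N)$. By the definition of a model, $\psi^m$ identifies $\ZZ[\zeta_m] \otimes L^{(p)}$ with the base change of $M_N$ to $\ZZ[\zeta_m] \otimes A_p^{v_p(N)}$. On $E$, the map $\psi^m$ from the component $p^j$ to the component $mp^j$ is the inclusion. This proves \eqref{datum of M} on the $m$-th branch.

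By Lemma~\ref{intersection}(b) the datum is coherent, so by Lemma~\ref{properties of datum}(c) the tuple $\Sys(M)$ is an adelic system. The construction is functorial, independent of the model, and compatible with tensor products.

\emph{Full faithfulness.} Since $M \subseteq E(\widehat{M}_1)$, a morphism is determined by its effect on $D$. Conversely, let $u: \Sys(M) \to \Sys(M')$ be a morphism. It induces a $P$-linear map $E \to E'$ commuting with all $\psi^n$. Choose models of $M$ and $M'$ as above, of a common level $N$. For $p \nmid N$, the map $\Ddag(u_p)$ carries $L^{(p)}$ into $L'^{(p)}$ by Proposition~\ref{level zero}. After replacing $N$ by a power of itself, the same holds for $p \mid N$. By the naturality in Theorem~\ref{de Rham}, our map $E \to E'$ then carries $E_p$ into $E'_p$ for every $p$. By \eqref{datum of M} and Lemma~\ref{intersection}(a), it carries $M_N$ into $M'_N$. The resulting morphism $M \to M'$ induces $u$.

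\emph{Essential surjectivity.} Let $\Sys$ be an adelic system. By Corollary~\ref{split models} and Proposition~\ref{level zero}, we can choose an integer $N$, divisible only by the primes at which $V_p$ is not crystalline, and split models $L^{(p)}$ of level $v_p(N)$ for all $p$. The associated datum is coherent by Lemma~\ref{properties of datum}(c). Theorem~\ref{patching} gives a finite projective $\HH_N$-module $M_N$ satisfying \eqref{datum of M}.

For each $n$, consider the finite projective $\HH_{Nn}$-modules $\HH_{Nn} \otimes_{\psi^n} M_N$ and $\HH_{Nn} \otimes M_N$. The linearization of $\psi^n$ on $E$ identifies their base changes to $P$. By Lemma~\ref{properties of datum}(b), it also identifies their base changes to $C_p^{v_p(Nn)}$ for every $p$. By Lemma~\ref{intersection}(a), it therefore identifies the two modules. Hence $M = \HH^\dagger \otimes M_N \subseteq E$ is a $\psi$-module with model $M_N$. By construction $\widehat{M}_1 = W$, and $M^{(p)} = \Ddag(T_p)$ compatibly with $\varphi$ and the $\gamma_a$. So $M$ is a global $(\varphi,\Gamma)$-module with $\Sys(M) \cong \Sys$. The assertions about levels have been proved along the way.
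\end{proof}

\begin{Cor} \label{Tannakian}
For global $(\varphi,\Gamma)$-modules $M$ and $M'$, the space $\Hom(M,M') \otimes \QQ$ consists of the linear maps $u: D \to D'$ which are induced, for every $p$, by an equivariant map $V_p \to V'_p$. The category of global $(\varphi,\Gamma)$-modules up to isogeny is neutral Tannakian over $\QQ$, with fiber functor $M \mapsto D$.
\end{Cor}
\begin{proof}
Such a map $u$ respects the de Rham lattices for almost all $p$. By Lemma~\ref{integral maps}, it carries $T_p$ into $T'_p$ for almost all $p$. So a nonzero integer multiple of $u$ is a morphism.

For the second assertion, the point is that kernels and cokernels exist. Given a morphism $u$, form its kernel and cokernel on $D$, and on each $T_p$ modulo torsion. They satisfy (i)--(iii) of Definition~\ref{adelic system}, because $D_{\dR}$ is exact and strict on de Rham representations. For almost all $p$, the map $\Delta(T_p) \to \Delta(T'_p)$ has the same rank modulo $p$ as $u$. The map of Wach modules then has the same rank at the closed point and the generic point of $\Spec A_p^0$. Its kernel and cokernel are therefore free, and their formation commutes with base change. They are the Wach modules of the kernel and cokernel of $u_p$, which gives (iv). The map from coimage to image is invertible up to isogeny by the first assertion.
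\end{proof}

\section{Associating $(\varphi,\Gamma)$-modules to smooth proper varieties}

To apply Theorem~\ref{classification} to geometry, we must compute de Rham lattices. For this we compare them with the lattices of \v{C}esnavi\v{c}ius and Koshikawa.

\begin{Lem} \label{geometric lattice}
Let $\mathcal{X}$ be a smooth proper $\ZZ_p$-scheme whose de Rham cohomology is torsion-free, and put $T = H^i_{\et}(\mathcal{X}_{\Qbar_p}, \ZZ_p)$. Then $T$ is free, $V = T[p^{-1}]$ is crystalline, and the de Rham comparison isomorphism of \cite{Sch13} identifies $\Delta(T)$ with $H^i_{\dR}(\mathcal{X}/\ZZ_p)$.
\end{Lem}
\begin{proof}
The first two assertions are in \cite[\S 14]{BMS18}. By a theorem of Fargues \cite[Theorem~4.28]{BMS18}, there is a unique finite free Breuil--Kisin--Fargues module $\mathcal{M}$ over $\Ainf$ with \'etale realization $T$ such that
\[
B_{\dR}^+ \otimes \mathcal{M} = B_{\dR}^+ \otimes D_{\dR}(V) \subseteq B_{\dR} \otimes V.
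\]
By \cite[Theorem~8.7]{CK19}, the lattice $\mathcal{O}_{\Cp} \otimes_\theta \mathcal{M}$ in $\Cp \otimes D_{\dR}(V)$ meets $D_{\dR}(V)$ in $H^i_{\dR}(\mathcal{X}/\ZZ_p)$.

Let $\Wach$ be the Wach module of $T$. Map $A^0$ to $\Ainf$ by sending $q$ to the Teichm\"uller lift of $(\zeta_{p^j})_j$. Then $\xi$ generates $\varphi(\ker \theta)$, so $\Ainf \otimes \Wach$ is a Breuil--Kisin--Fargues module with \'etale realization $T$. The resulting map $\Wach \to B_{\dR} \otimes V$ is the composition of $\varphi^j$ with the map $\varphi^{-j}$ of Theorem~\ref{de Rham}. By Proposition~\ref{level zero}, its image therefore spans $B_{\dR}^+ \otimes D_{\dR}(V)$. Hence $\Ainf \otimes \Wach = \mathcal{M}$. Since $\theta(\pi) = 0$, we get $\mathcal{O}_{\Cp} \otimes_\theta \mathcal{M} = \mathcal{O}_{\Cp} \otimes \Delta(T)$.
\end{proof}

\begin{Thm} \label{varieties}
For every smooth proper $\QQ$-scheme $X$ and every $i \geq 0$, there is a global $(\varphi,\Gamma)$-module $M^i(X)$, contravariant in $X$ and compatible with cup products, with the following properties.
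\begin{enumerate}
\item[(a)] We have $\widehat{M^i(X)}_1 = \Fil^0(H^i_{\dR}(X/\QQ) \otimes \QQ((t)))$.
\item[(b)] For every prime $p$, we have
\[
A_p^\dagger \otimes M^i(X) = \Ddag\big(H^i_{\et}(X_{\Qbar_p}, \ZZ_p)/\mathrm{torsion}\big).
\]
\item[(c)] If $X$ extends to a smooth proper scheme over $\ZZ[n^{-1}]$, then $M^i(X)$ has a model whose level is a power of $n$.
\item[(d)] If $X$ is projective, then for every prime $\ell$ the module $M^i(X)$ determines the semisimplification of $H^i_{\et}(X_{\Qbar}, \QQ_\ell)$ as a representation of $G_\QQ$.
\end{enumerate}
\end{Thm}
\begin{proof}
Take $D = H^i_{\dR}(X/\QQ)$ with the Hodge filtration, take $T_p$ as in (b), and let $\alpha_p$ be the de Rham comparison isomorphism. After inverting finitely many primes, $X$ extends to a smooth proper scheme with free de Rham cohomology. By Lemma~\ref{geometric lattice}, these data form an adelic system. Theorem~\ref{classification} gives $M^i(X)$ together with (a) and (b).

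At a prime of good reduction, $V_p$ is crystalline, and $\alpha_p$ identifies the Frobenius of $D_{\mathrm{cris}}(V_p)$ with the crystalline Frobenius \cite[Theorem~14.6]{BMS18}, \cite{TT19}. The first fact gives (c). By the second fact and \cite{KM74}, $M^i(X)$ determines the characteristic polynomial of Frobenius on $\ell$-adic cohomology at almost all primes. Part (d) follows by Chebotarev's theorem.
\end{proof}

A variety over a number field $K$ may be viewed as a $\QQ$-scheme. Its modules $M^i(X)$ are then modules over the ring $\HH^\dagger(K) := M^0(\Spec K)$.

We also define modules for Artin motives. Let $T$ be a finite free $\ZZ$-module on which $G_\QQ$ acts through a finite quotient $\Gal(K/\QQ)$. Put $D = (\Qbar \otimes T)^{G_\QQ}$, with filtration concentrated in degree $0$, and $T_p = \ZZ_p \otimes T$. Put $D_\ZZ = (\mathcal{O}_K \otimes T)^{G_\QQ}$. For $p$ unramified in $K$, the Wach module of $T_p$ is $A_p^0 \otimes D_\ZZ$. We thus obtain an adelic system, and hence a global $(\varphi,\Gamma)$-module $M(T)$.

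\begin{Thm} \label{full faithfulness}
\begin{enumerate}
\item[(a)] The tensor functor $T \mapsto M(T)$ is fully faithful.
\item[(b)] For every number field $K$, the ring $\HH^\dagger(K)$ is finite \'etale over $\HH^\dagger$ of degree $[K:\QQ]$.
\item[(c)] For abelian varieties $X$ and $Y$ over $K$, the group $\Hom_K(X,Y)$ maps isomorphically to the group of $\HH^\dagger(K)$-linear morphisms $M^1(Y) \to M^1(X)$.
\end{enumerate}
\end{Thm}
\begin{proof}
For (a), by duality it suffices to compute morphisms from the unit object to $M(T)$. Such a morphism is an element $x \in (\Qbar \otimes T)^{G_\QQ}$ whose image in $\Qbar_p \otimes T$ lies in $\ZZ_p \otimes T$ for every $p$. The coordinates of $x$ in a basis of $T$ generate a Galois extension of $\QQ$ in which every prime splits. Hence they are rational, and then they are integers. So $x \in T^{G_\QQ}$.

For (b), we have $\HH^\dagger(K) = M(T)$, where $T$ is the ring of integer-valued functions on $\Hom(K,\Qbar)$. The multiplication map $T \otimes T \to T$ has an equivariant $T \otimes T$-linear section. Applying the tensor functor $M$, we see that the finite projective $\HH^\dagger$-algebra $\HH^\dagger(K)$ is separable.

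For (c), injectivity can be seen on de Rham cohomology. An $\HH^\dagger(K)$-linear morphism gives a $K$-linear map $u: H^1_{\dR}(Y) \to H^1_{\dR}(X)$ which commutes with the crystalline Frobenius at almost all places. Every such map is induced by some $f \in \Hom_K(X,Y) \otimes \QQ$. This is a consequence of Bost's algebraicity theorem \cite{Bos01}; see \cite[\S 7.4]{And04} or \cite[Theorem~3.3.5]{ABB17}. Since $u$ determines the maps $u_p$, the element $f$ respects the $p$-adic Tate modules for every $p$. Hence $f \in \Hom_K(X,Y)$.
\end{proof}

\begin{Rmk}
Parts (a) and (b) are the forms taken in our theory by the full faithfulness anticipated in \cite[\S 8]{DK15} and by the almost purity theorem \cite[Theorem~7.1]{DK15}. At a prime $p$ unramified in $K$, the level $0$ model for $\HH^\dagger(K)$ is $\mathcal{O}_K \otimes A_p^0$, and $\iota_j$ acts on $\mathcal{O}_K \otimes \ZZ_p$ by the $j$-th power of the inverse of Frobenius. This is the twisted gluing which defines the Habiro ring of $K$ in \cite{GSWZ}. At the ramified primes, which are inverted there, $\HH^\dagger(K)$ is glued by overconvergence.
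\end{Rmk}

\begin{Rmk} \label{limits}
Let $X$ be smooth and projective over $\QQ$, and twist by the module of Example~\ref{Tate twist}. By Corollary~\ref{Tannakian}, the morphisms up to isogeny from the unit object to $M^{2i}(X)(i)$ are the classes in $H^{2i}_{\dR}(X/\QQ)$ which correspond, for every $p$, to $G_{\QQ_p}$-invariant classes in $H^{2i}_{\et}(X_{\Qbar_p}, \QQ_p(i))$. Full faithfulness for all pure motives is thus the assertion that these classes are algebraic. This would follow from Ogus's conjectures \cite{Ogu82}, \cite[\S 7.4]{And04}, and we do not prove it.

Not every global $(\varphi,\Gamma)$-module comes from a motive. Indeed, an arbitrary choice of an unramified character $G_{\QQ_p} \to \ZZ_p^\times$ for each $p$ underlies an adelic system of rank one. It would be interesting to find a condition at the archimedean place which singles out the motivic objects.
\end{Rmk}

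\end{document}
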